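# The denominator of Borel Eisenstein classes for $\mathrm{GL}_n$ over imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harder conjectured that denominators of Eisenstein cohomology classes are governed by special values of $L$-functions. We consider the classes of degree $n(n-1)/2$ on $\mathrm{GL}_n$ over an imaginary quadratic field that are induced from the Borel subgroup. For every $n$, weight and level, we prove that the denominator at a split prime $p$ is exactly a product of Hecke $L$-values, one for each positive root. The prime must not divide the level and must satisfy a genericity condition, which holds as soon as $p$ is large compared with $n$ and the weight. At inert primes we show that the same product is an upper bound.

## 1. Introduction

Let $K\subset\mathbb C$ be an imaginary quadratic field, $\mathcal O$ its ring of integers and $\mathfrak f$ a nonzero ideal. For $n\ge2$, let $Y_n(\mathfrak f)$ be the locally symmetric space of $\mathrm{GL}_{n}/K$ of full level $\mathfrak f$. Fix a prime $p>n+1$ unramified in $K$, and a valuation ring $R\subset\overline{\mathbb Q}$ above $p$. Two dominant weights $\lambda,\mu\in\mathbb Z^n$ define a local system $M$ of $R$-modules on $Y_n(\mathfrak f)$; see Section 3.1.

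Let $\chi=(\chi_1,\dots,\chi_n)$ be Hecke characters of conductor dividing $\mathfrak f$, where $\chi_i$ has infinity type $(-a_i,\mu_i)$ and $a_i=\lambda_i+n+1-2i$. A vector $f$ in the induced representation $I(\chi,\mathfrak f)$ gives a class of degree $N_n=n(n-1)/2$ on the Borel stratum of the Borel–Serre boundary. Eisenstein summation turns it into a class $\mathrm{Eis}(f)$ on $Y_n(\mathfrak f)$. We compare the lattices
$$\mathcal L_0=\operatorname{Im}\big(H^{N_n}(Y_n(\mathfrak f);M)\to H^{N_n}(Y_n(\mathfrak f);M_{\mathbb C})\big),\qquad \mathcal L_{\rm Eis}=\mathrm{Eis}\big(I_R(\chi,\mathfrak f)\big),$$
where $I_R$ is the lattice of integral vectors. The denominator is
$$\mathrm{Den}(\mathcal L_{\rm Eis})=\{c\in\overline{\mathbb Q}\mid c\,\mathcal L_{\rm Eis}\subset\mathcal L_0\}.$$

Harder's conjecture [Ha] predicts that such denominators come from $L$-values. For $\mathrm{SL}_2(\mathbb Z)$ this is a theorem; see [BS]. For Bianchi manifolds, Berger [Be] bounds the denominator from below by a Hecke $L$-value in many cases. Branchereau [Br] uses Sczech's cocycle to bound it from above, in level one and for trivial coefficients, and obtains an equality when the class number is one. For $\mathrm{GL}_n$, Bergeron–Charollois–García [BCG] and Kings–Sprang [KS] construct integral Eisenstein classes of degree $n-1$; see also [Du]. All these classes come from maximal parabolic subgroups. We know of no earlier determination of a denominator in higher parabolic rank, where many $L$-functions occur in the constant term at once. The main result of this paper treats the Borel subgroup for every $n$.

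Let $\mathcal N$ be the norm character and put $\chi_{ij}=\chi_i\chi_j^{-1}\mathcal N^{\,j-i-1}$. For $i<j$ the value $L(\chi_{ij},0)$ is critical. Remove the Euler factors at $\mathfrak f$, normalize by a CM period as in Section 2.1, and set
$$\mathbf L_{\mathfrak f}(\chi)=\prod_{i<j}L^{\rm alg}_{\mathfrak f}(\chi_{ij},0).$$
We call $\chi$ *generic* if there are primes $\mathfrak l,\mathfrak l'\nmid p\mathfrak f$ such that $1-\chi_{ij}(\mathfrak l)$ and $1-\chi_{ji}(\mathfrak l')$ are units of $R$ for all $i<j$. By Lemma 2.2, every $\chi$ is generic when
$$p>n+1+\max(\lambda_1-\lambda_n,\ \mu_1-\mu_n).\tag{1.1}$$

**Theorem** (Theorems 4.1 and 4.5). *Suppose that $\mathfrak f$ is prime to $p$, that $\chi$ is generic and that $\mathbf L_{\mathfrak f}(\chi)\neq0$. Then $\mathbf L_{\mathfrak f}(\chi)R\subset \mathrm{Den}(\mathcal L_{\rm Eis})$. If $p$ splits in $K$, then*
$$\mathrm{Den}(\mathcal L_{\rm Eis})=\prod_{i<j}L^{\rm alg}_{\mathfrak f}(\chi_{ij},0)\,R.$$

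The hypothesis $\mathbf L_{\mathfrak f}(\chi)\ne0$ ensures that the Eisenstein series has no pole. It is automatic when $\lambda_i-\mu_i$ is independent of $i$, because the $L$-values then lie on the right edge of the critical strip. These are the only weights that can carry cuspidal cohomology.

Here is the result in the setting of [Br]. Suppose that $\mathcal O^\times=\{\pm1\}$ and let $\chi_\circ$ be an unramified character of type $(-2,0)$. Take $\mathfrak f=\mathcal O$ and $\chi_i=\chi_\circ^{\,n-i}$, so that $M$ is trivial on $\mathrm{SL}_n$.

**Corollary** (Corollary 4.6). *At every split prime $p>n+1$, the level one class has denominator*
$$\prod_{k=1}^{n-1}L^{\rm alg}(\chi_\circ^k\mathcal N^{k-1},0)^{\,n-k}.$$
*For class number one and $n=3$ this is $G_2^2\,(g_2-12G_2^2)$, where $G_2$ and $g_2$ are the usual invariants of the period lattice.*

| $D$ | $-7$ | $-8$ | $-11$ | $-19$ | $-43$ | $-67$ | $-163$ |
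|---|---|---|---|---|---|---|---|
| $G_2$ | $\frac12$ | $\frac12$ | $2$ | $2$ | $12$ | $2\cdot19$ | $2^2\cdot181$ |
| $g_2-12G_2^2$ | $2^5$ | $3^3$ | $2^3\cdot3^3$ | $2^3\cdot13$ | $2^4\cdot107$ | $2^3\cdot7^2\cdot31$ | $2^4\cdot150473$ |

*Table 1. The two factors for $K=\mathbb Q(\sqrt D)$, computed from the tables in [Br].*

For instance, $107$ splits in $\mathbb Q(\sqrt{-43})$. The Bianchi class is integral at this prime, whereas the class of degree three for $\mathrm{SL}_3(\mathcal O)$ has denominator $107$.

*Remark 1.1.* At inert primes we prove only the upper bound. Ramified primes, primes $p\le n+1$ and non-generic characters are not treated.

**Outline of the proof.** Put $m=n-1$. Through Godement sections [Ja], a Borel Eisenstein series on $\mathrm{GL}_n$, multiplied by $m$ of the $L$-values, is a theta lift from $\mathrm{GL}_m$. We realize the theta kernel as a differential form, related to those of [BCG]. As in [KS], it comes from a coherent class on a CM abelian scheme that is determined by its residue. To pair it with an Eisenstein class, however, we need integrality *with compact supports* in the $\mathrm{GL}_m$ variable. We prove this using local cohomology along abelian subschemes that vary with the point of the symmetric space. The upper bound follows by induction on $n$.

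For the lower bound we restrict the class to $Y_m$ and pair it with a second Eisenstein class, whose denominator is controlled by the upper bound. The period is an integral over an open orbit, of the kind studied in [LLSS]. For $n=2$ it is a toroidal integral as in [Be]. Its numerator is a product of $m^2$ Hecke $L$-values. Gillard's theorem on $\mu$-invariants lets us make all their valuations arbitrarily small at the same time.

## 2. Hecke characters, $L$-functions and local integrals

We write $x\sim y$ if $x\in R^\times y$. Let $\mathfrak p$ be the prime of $\mathcal O$ below $R$. If $p$ splits we write $p\mathcal O=\mathfrak p\mathfrak q$. Throughout, $m=n-1$.

### 2.1. Periods and $L$-functions

Let $E/R$ be an elliptic curve with CM by $\mathcal O$, with a generating differential whose period lattice is $\Omega\mathcal O$.

A Hecke character of type $(-a,b)$ is a character $\nu$ of the finite ideles, with open kernel, such that $\nu(\alpha)=\alpha^{-a}\bar\alpha^{b}$ on $K^\times$. It takes values in $R^\times$ on ideles that are units at $p$. If $p$ splits and $\nu$ is unramified at $p$, then $\nu(\mathfrak p)\sim p^{-a}$ and $\nu(\mathfrak q)\sim p^b$. We call $\nu$ *critical* if $a\ge1$ and $b\ge0$, and then put
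$$L^{\rm alg}_{\mathfrak f}(\nu,s)=\Gamma(a+s)\,(2\pi i)^b\,\Omega^{-a-b}\prod_{v\nmid\mathfrak f}\big(1-\nu(v)\mathcal N(v)^{-s}\big)^{-1}.$$
The value at $s=0$ is algebraic, by Damerell's theorem. For $i<j$ the character $\chi_{ij}$ has type $(-a_{ij},b_{ij})$ with
$$a_{ij}=\lambda_i-\lambda_j+j-i+1\ge2,\qquad b_{ij}=\mu_i-\mu_j+j-i-1\ge0 .$$

**Proposition 2.1.** *Let $p\ge5$ be split and $\mathfrak f$ prime to $p$. Let $\nu$ be critical, of conductor dividing $\mathfrak f$, with reduction ramified at some prime of $\mathfrak f$. Let $\nu_1$ run over the finite order characters of the $\mathbb Z_p$-extension of $K$ unramified outside $\mathfrak q$. As the order of $\nu_1$ tends to infinity,*
$$\limsup\ \operatorname{ord}_pL^{\rm alg}_{\mathfrak{fq}}(\nu\nu_1,0)\le0 .$$

*Proof.* We use three known facts on Katz's $p$-adic $L$-function $L_p$, which is given by an integral measure.

1. For $\nu'$ critical and unramified at $\mathfrak p$, the value $L_p(\nu')$ is a unit times $(1-\nu'(\mathfrak p)^{-1}p^{-1})L^{\rm alg}_{\mathfrak{fq}}(\nu',0)$; see [dS, II.4.14] and [HT, Theorem II].
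2. If $\mathfrak f$ is the exact prime-to-$p$ conductor, then $L_p(\nu')$ is a unit times $L_p(\check\nu')$, where $\check\nu'(\mathfrak a)=\nu'(\bar{\mathfrak a})^{-1}\mathcal N(\mathfrak a)^{-1}$; see [dS, II.6.4] and [HT].
3. For a finite order character $\nu'$ with nontrivial prime-to-$p$ conductor, the branch of $L_p$ through $\nu'$ along the $\mathbb Z_p$-extension unramified outside $\mathfrak p$ has $\mu$-invariant zero. This is Gillard's theorem [Gi]; see also [dS, III.2.12] and [OV].

Euler factors have $\mu$-invariant zero, since no finite prime splits completely in these $\mathbb Z_p$-extensions. Moreover, the reduction of a branch depends only on the reduction of $\nu'$. Hence (3) holds for $\check\nu$. By (2), the function $\nu_1\mapsto L_p(\nu\nu_1)$ is a power series with nonzero reduction. By Weierstrass preparation its valuation at $\nu_1$ tends to $0$. The Euler factor in (1) lies in $R$, and the claim follows. ∎

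### 2.2. Generic characters

The reduction of a Hecke character is a ray class character. Hence, for generic $\chi$, there are infinitely many choices for each of $\mathfrak l$ and $\mathfrak l'$.

**Lemma 2.2.** *If (1.1) holds, then $\chi$ is generic.*

*Proof.* We have $2\le a_{ij}<p-1$ and $2\le b_{ij}+2<p-1$. On a prime $(\alpha)$ with $\alpha\equiv1\bmod\mathfrak f$, the characters $\chi_{ij}$ and $\chi_{ji}^{-1}=\chi_{ij}\mathcal N^2$ take the values $\alpha^{-a_{ij}}\bar\alpha^{b_{ij}}$ and $\alpha^{2-a_{ij}}\bar\alpha^{b_{ij}+2}$.

Suppose that $p$ splits. For $\mathfrak l$, take $\alpha$ to be a primitive root modulo $\mathfrak p$ and $1$ modulo $\mathfrak q$. For $\mathfrak l'$, exchange $\mathfrak p$ and $\mathfrak q$. If $p$ is inert, take $\alpha$ to generate $\mathbb F_{p^2}^\times$ in both cases and use $\bar\alpha\equiv\alpha^p$. ∎

### 2.3. Local integrals

Let $F$ be $\mathbb C$, or a non-archimedean local field with residue field $\mathbb F_q$. We treat the two cases together with the following dictionary.

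| | $F=\mathbb C$ | $F$ non-archimedean |
|---|---|---|
| a *norm* $h$ | a positive hermitian form | a lattice |
| the *size* of $x$ | $h(x,x)$ | $\min\{\lvert c\rvert : x\in ch\}$ |
| measure on the norms of $F^m$ | $\lvert(2\pi)^{-N_m}\det(h)^{-m}\bigwedge dh_{ij}\rvert$ | counting measure |
| $e(a,b)$ | $\exp(-\operatorname{tr}a^{-1}b)$ | $1$ if $a\subset b$, else $0$ |
| $\zeta(s)$ | $\Gamma(s)$ | $(1-q^{-s})^{-1}$ |

For an invertible matrix $\gamma$, let $r_i(\gamma,h)$ be the size of its $i$-th column in the quotient by the previous columns. Write $r(\gamma,h)^{-s}=\prod_i r_i^{-s_i}$. When the arguments of $\zeta$ have positive real part,
$$\int e(a,b)\,r(\gamma,a)^{-s}da=r(\gamma,b)^{-s}\prod_{i=1}^m\zeta(s_i+i-m),\tag{2.1}$$
$$\int e(a,b)\,r(\gamma,b)^{-s}db=r(\gamma,a)^{-s}\prod_{i=1}^m\zeta(1-i-s_i).\tag{2.2}$$
Indeed, (2.1) reduces to $\gamma=b=1$. It is then Gindikin's gamma integral, or the count of sublattices by Hermite normal form. Passing to dual norms gives (2.2).

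Embed $\mathrm{GL}_m$ in $\mathrm{GL}_n$ by $g\mapsto g\oplus1$. Let $B$ denote the upper triangular subgroups, and $U$, $U^-$ the upper and lower unipotent ones. Define two matrices by their columns:
$$\gamma_0=(e_1+e_n,\dots,e_m+e_n,\,e_n),\qquad \gamma_0'=(e_m,\dots,e_1).$$
An element of $\mathrm{GL}_m$ fixing both flags is diagonal and preserves the hyperplane $x_n=x_1+\dots+x_m$. So it is trivial, over any ring. Since $N_n+N_m=m^2$, the orbit map
$$\mathrm{GL}_m\longrightarrow \mathrm{GL}_n/B\times\mathrm{GL}_m/B,\qquad g\longmapsto(g\gamma_0,g\gamma_0')\tag{2.3}$$
is an open immersion over $\mathbb Z$.

The next lemma is the spherical case of the integrals in [LLSS]. We include a proof because we need the exact constant over $\mathbb C$.

**Lemma 2.3.** *Let $s\in\mathbb C^n$ and $s'\in\mathbb C^m$, and put $\sigma_i=s_i+i$, $\sigma'_j=s'_j+j-n$. If the real parts of $\sigma_1,-\sigma'_m,\sigma_2,\dots,\sigma_m,-\sigma'_1,\sigma_n$ are strictly decreasing, then*
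$$I_n:=\int r(\gamma_0,h\oplus1)^{-s}r(\gamma_0',h)^{-s'}dh=\frac{\prod_{i+j\le n}\zeta(\sigma_i+\sigma_j')\prod_{i+j>n}\zeta(1-\sigma_i-\sigma'_j)}{\prod_{i<j\le n}\zeta(1+\sigma_i-\sigma_j)\prod_{i<j\le m}\zeta(1+\sigma'_i-\sigma'_j)}.$$

*Proof.* For real parameters all integrands below are positive, so the computation also proves absolute convergence. Nothing changes if we add a constant to all $s_i$ and subtract it from all $s'_j$.

First normalize $s_n=0$, and let $c(x)=x_1+\dots+x_m$. Then $r(\gamma_0,h\oplus1)^{-s}=r(1,b)^{-s}$, where $b$ is the pullback of $h\oplus1$ by $x\mapsto(x,c(x))$. We have $e(a,b)=e(a,h)e_c(a)$, where $e_c(a)=e(c_*a,1)$ and $c_*a$ is the quotient norm on $F$. Apply (2.1) to $b$, and then (2.2) to $h$:
$$I_n\prod_{i\le m}\zeta(1+\sigma_i-\sigma_n)=J\prod_{j\le m}\zeta(1-\sigma_n-\sigma'_j),\qquad J=\int e_c(a)\,r(1,a)^{-s}r(\gamma'_0,a)^{-s'}da.$$

In $J$, normalize $s'_1=0$ instead. The last factor then depends only on the quotient norm $\bar a$ on $F^m/Fe_m$. Write it by (2.2) as an integral against $e(\bar a,b)$. The isomorphism $x\mapsto(x\bmod e_m,\,c(x))$ turns $e(\bar a,b)e_c(a)$ into $e(a,b\oplus1)$. It also turns the standard basis into the matrix $\gamma_0$ of size $m$. Integrating over $a$ by (2.1) gives
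$$J\prod_{j\ge2}\zeta(1+\sigma'_1-\sigma'_j)=I_m\big((s_1,\dots,s_m),(s'_2,\dots,s'_m)\big)\prod_{i\le m}\zeta(\sigma_i+\sigma'_1).$$
The lemma follows by induction from $I_1=1$. ∎

## 3. Eisenstein cohomology

### 3.1. Integral structure

Let $X_n$ be the cone of positive hermitian forms on $\mathbb C^n$. Let $\mathcal K_n(\mathfrak f)\subset \mathrm{GL}_n(\widehat{\mathcal O})$ be the principal congruence subgroup, and
$$Y_n(\mathfrak f)=\mathrm{GL}_n(K)\backslash\big(X_n\times \mathrm{GL}_n(\mathbb A_f)/\mathcal K_n(\mathfrak f)\big)=\bigsqcup_g\Gamma_g\backslash X_n .$$
We always take the representatives $g$ with $p$-component in $\mathrm{GL}_n(\mathcal O\otimes\mathbb Z_p)$.

Let $\Delta_\lambda$ be the Weyl module of highest weight $\lambda$. For a partition $\lambda$ it is a polynomial functor over $\mathbb Z$, and its highest weight vector is a tensor product of vectors $e_1\wedge\dots\wedge e_k$. Put
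$$M=M_{\lambda,\mu}=\Delta_\lambda\big((R^n)^\vee\big)\otimes\Delta_\mu(R^n).$$
An element $\gamma\in\mathrm{GL}_n(\mathbb C)$ acts on $M_{\mathbb C}$ through $\gamma$ on the first factor and through $\bar\gamma$ on the second. The groups $\Gamma_g$ preserve $M$. Let $v_0=v^-\otimes v^+$, where $v^-$ and $v^+$ generate the lines of weight $-\lambda$ and $\mu$.

A closed $M_{\mathbb C}$-valued form is *integral* if its class comes from cohomology with coefficients in $M$. This can be tested on a covering of degree prime to $p$. Since $p>n+1$, the group $\mathrm{GL}_n(\mathbb F_\ell)$ has order prime to $p$ whenever $\ell$ is a primitive root modulo $p$. Adding a split prime above such an odd $\ell$ to the level, we may treat all our orbifolds as manifolds.

### 3.2. The Eisenstein map

For $\gamma\in \mathrm{GL}_n(\mathbb C)$ and $h\in X_n$, there is a unique $u=u(\gamma,h)\in U(\mathbb C)$ such that the columns of $\gamma u$ are $h$-orthogonal. Define a form on $X_n$ by
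$$\omega_\gamma=(\gamma u)v_0\;du,\qquad du=\bigwedge_{i<j}du_{ij}.$$
As $\bar u$ fixes $v^+$, this is the pullback of a holomorphic form of top degree on $U(\mathbb C)$, so it is closed. For $b\in B(\mathbb C)$ we have $\omega_{\gamma b}=\prod_i b_{ii}^{-a_i}\bar b_{ii}^{\,\mu_i}\,\omega_\gamma$.

Let $I(\chi,\mathfrak f)$ be the space of functions on $\mathcal K_n(\mathfrak f)\backslash \mathrm{GL}_n(\mathbb A_f)$ with $f(gb)=\chi(b)^{-1}f(g)$ for $b\in B(\mathbb A_f)$. Let $I_R(\chi,\mathfrak f)$ consist of those that are $R$-valued on $\mathrm{GL}_n(\widehat{\mathcal O})$. For $s\in\mathbb C^n$, let $f_s$ be the section for $(\chi_i\mathcal N^{-s_i})_i$ that agrees with $f$ on $\mathrm{GL}_n(\widehat{\mathcal O})$. Set
$$\mathrm{Eis}(f,s)(h,g)=\sum_{\gamma\in \mathrm{GL}_n(K)/B(K)}f_s(g^{-1}\gamma)\,r(\gamma,h)^{-s}\,\omega_\gamma(h).$$
This converges for $\operatorname{Re}(s_i-s_{i+1})\gg0$. By Langlands' theorem it continues to a meromorphic family of automorphic forms, with growth bounds locally uniform in $s$ [MW, IV.1]. We write $\mathrm{Eis}(f)=\mathrm{Eis}(f,0)$ when the series is holomorphic there. For $n=2$ and trivial coefficients $\omega_1=dz$, as in [Br].

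### 3.3. An integral theta lift

In this section and the next we assume that $\chi_n=1$ and that $\mathfrak f$ is prime to $\mathfrak p$. Then $\lambda^\circ=(\lambda_i-m)_i$ and $\mu$ are partitions with last entry $0$. Put
$$k=\textstyle\sum\lambda^\circ_i,\qquad l=\sum\mu_i,\qquad d=mn .$$
The characters $\chi'=(\chi_1,\dots,\chi_m)$ belong to the module $M'$ of $\mathrm{GL}_m$ with weights $(\lambda^\circ_i+n)_{i\le m}$ and $(\mu_i)_{i\le m}$.

**The form.** Let $Z=\mathrm{Hom}(\mathbb C^m,\mathbb C^n)$ and $X=X_n\times X_m$. For $(h,h')\in X$ and $z\in Z$, let $\xi=h'^{-1}\,\bar z^t\,h$ be the adjoint of $z$, and put $t=|z|^2=\operatorname{tr}(\xi z)$. For a second $n\times m$ matrix $w$, the map
$$S(\xi,w)=\Delta_{\lambda^\circ}(\xi^t)\otimes\Delta_\mu(w):M'_{\mathbb C}\to M_{\mathbb C}$$
is a polynomial of bidegree $(k,l)$ with integer coefficients. Choose $\rho_0\in C_c^\infty(0,1)$ with $\int\rho_0(t)t^{d-1}dt=\Gamma(d)$, and let $\rho=(-1)^k\rho_0^{(k)}$. Define
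$$\varphi(z,w)=\rho(t)\,S(\xi,w)\,d\xi,\qquad d\xi=d\xi_1\wedge\dots\wedge d\xi_d,$$
where the $\xi_i$ are the entries of $\xi$. This is a form on $X\times Z$. It is equivariant for $\mathrm{GL}_n(\mathbb C)\times\mathrm{GL}_m(\mathbb C)$, which acts on $w$ through complex conjugation. The factor $d\xi$ accounts for the shifts of $\lambda^\circ$ by $m$ and $n$.

Let $\mathbf d=d_X+\bar\partial_z$. Since $\mathbf dt=\operatorname{tr}(d\xi\,z)$, we have $\mathbf d\varphi=0$. More precisely, put
$$\Psi=-t^{-d}\Big(\int_t^\infty\rho_0(x)x^{d-1}dx\Big)\sum_i(-1)^{i-1}\xi_i\,d\xi_1\wedge\cdots\widehat{d\xi_i}\cdots\wedge d\xi_d .$$
This current is supported in $|z|\le1$. Near $z=0$ it is a multiple of the Bochner–Martinelli form, and its components involving differentials along $X$ are too mild to leave a residue. Hence $\mathbf d\Psi=\rho_0(t)d\xi-\delta_0$, where the Dirac current $\delta_0$ represents the local cohomology class $\pm1/(z_1\cdots z_d)$. Applying the operator $S(-\partial_z,w)$ gives
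$$\varphi=S(-\partial_z,w)\delta_0+\mathbf d\big(S(-\partial_z,w)\Psi\big).\tag{3.1}$$

**The kernel.** Let $\mathfrak l\ne\mathfrak l'$ be primes not dividing $p\mathfrak f$. Let $\Phi$ be an $R$-valued function on $\mathrm{Mat}_{n\times m}(\widehat{\mathcal O})$, extended by zero, which is a product of three factors:

- a function of $x\bmod\mathfrak f$;
- the characteristic function of the matrices $x$ of rank $m$ modulo $\mathfrak l$;
- the sum $\sum_{y_0}\mathbf e(\operatorname{tr}y_0x)$ over all $y_0\in\mathrm{Mat}_{m\times n}(\mathcal O/\mathfrak l')$ of rank $m$, where $\mathbf e$ is a nontrivial character of $\mathcal O/\mathfrak l'$.

Define a closed $d$-form on $Y_n(\mathfrak f)\times Y_m(\mathfrak f)$, and the associated lift, by
$$\theta=\frac{(2\pi i)^l}{\Omega^{d+k+l}}\sum_{x\in \mathrm{Mat}_{n\times m}(K)}\Phi(g^{-1}xg')\,\varphi(x,\bar x),\qquad\Theta(\alpha)=\int_{Y_m(\mathfrak f)}\theta\wedge\alpha .$$

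**Proposition 3.1.** *The form $\theta$ decreases rapidly along $Y_m(\mathfrak f)$, locally uniformly on $Y_n(\mathfrak f)$. If $\alpha$ is a closed integral $M'_{\mathbb C}$-valued form of moderate growth, then $\Theta(\alpha)$ is closed and integral.*

*Proof.* **Step 1. Reduction to one torsion point and one character.** Fix components $g,g'$, with associated lattices $\Lambda\subset K^n$ and $\Lambda'\subset K^m$. Put $L_0=\mathrm{Hom}(\Lambda',\Lambda)$ and $L=\mathfrak{fl}L_0$.

On $L_0$, the function $\Phi(g^{-1}\cdot g')$ is an $R$-linear combination of functions $y\cdot\mathbf 1_{x+L}$. Here $x\in\mathfrak l'L_0$ is injective modulo $\mathfrak l$, and $y=\mathbf e(\operatorname{tr}y_0\,\cdot)$ for a surjection $y_0:\Lambda/\mathfrak l'\Lambda\to\Lambda'/\mathfrak l'\Lambda'$. The group $\Gamma_g\times\Gamma_{g'}$ permutes these functions and preserves their coefficients. Transfer preserves integrality. So it suffices to treat one such function, on $\Gamma\backslash X$, where $\Gamma$ is its stabilizer.

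Let $\mathcal F$ be the holomorphic vector bundle on $Z/L$ whose sections are the $\mathrm{Hom}(M',M)_{\mathbb C}$-valued functions $F(z,w)$, polynomial of degree at most $l$ in $w$, such that $F(z+b,w+\bar b)=y(b)^{-1}F(z,w)$ for $b\in L$. Then
$$\tilde\theta=\frac{(2\pi i)^l}{\Omega^{d+k+l}}\sum_{b\in L}y(b)\,\varphi(z+b,w+\bar b)$$
is a $\mathbf d$-closed $\mathcal F$-valued form on $X\times Z/L$. Our kernel is its value at the $\Gamma$-fixed point $(x,\bar x)$.

Call $v\in L$ *good* if $y$ is nontrivial on $\mathcal Ov$. Let $\delta:X\to\mathbb R_{>0}$ be the least length of a good vector.

**Step 2. Behaviour at infinity.** Let $h$ stay in a compact set. By finiteness of the class number, a short vector of an $\mathcal O$-lattice can be replaced by one of comparable length that is nonzero modulo a given prime. We use this twice.

(a) *The function $\delta$ is comparable to the least length of a nonzero vector of $\Lambda'^\vee$.* If $\ell\in\Lambda'^\vee$ is nonzero modulo $\mathfrak l'$, then $\ell\circ y_0\ne0$. Hence $e\otimes\ell$ is good for some $e$ in a fixed generating set of $\mathfrak{fl}\Lambda$. The reverse inequality holds for all nonzero vectors of $L$.

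(b) *Let $C>0$ and suppose that $\Lambda'$ has a sufficiently short nonzero vector. Then some $e\in\Lambda'$ is killed by all $v\in L$ with $|v|\le C$ and satisfies $x(e)\notin\mathfrak l\Lambda$. Moreover, $x+L$ is at distance greater than $C$ from the complex span of these $v$.* Take $e$ short and nonzero modulo $\mathfrak l$. Then use $|z(e)|\le|z||e|$, the inclusion $L(e)\subset\mathfrak l\Lambda$, and the discreteness of $\Lambda$.

By (b), the kernel vanishes unless the nonzero vectors of $\Lambda'$ have length bounded below. On that region, Mahler's criterion shows that $\delta\ge\epsilon$ defines a compact subset of $Y_m(\mathfrak f)$, and moderate growth means $O(\delta^{-C})$.

Expand $\tilde\theta$ in a Fourier series in $z$, with $w-\bar z$ fixed. Each frequency restricts to $y^{-1}$ on $L$. It is therefore nontrivial, of bounded order, on $\mathcal Ov$ for the shortest good $v$, so its norm is $\gg\delta^{-1}$. In orthonormal coordinates, $\varphi$ is a fixed smooth form of compact support in $z$. Hence the sum of the norms of the Fourier terms is $O(\delta^N)$ for every $N$, and likewise for derivatives. This proves the first assertion.

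**Step 3. Cutting off.** For a good $v$, let $\bar\partial_v$ be the antiholomorphic derivative in the direction $v$, and let $\iota_v$ be the corresponding contraction. On a Fourier mode, $\bar\partial_v$ is a scalar bounded away from zero plus a nilpotent operator in $w$. So it is invertible. Its inverse acts separately on each translate of the elliptic curve $E_v$, the image of $\mathbb Cv$ in $Z/L$. The operator $k_v=\iota_v\bar\partial_v^{-1}$ satisfies $\mathbf dk_v+k_v\mathbf d=1$.

Choose a smooth $\kappa$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\epsilon\le\frac12$ put $\kappa_v=\kappa(|v|/\epsilon)$ and
$$\Pi_v=1-(\mathbf d\,\kappa_vk_v+\kappa_vk_v\,\mathbf d)=1-\kappa_v-d\kappa_v\wedge k_v,\qquad\tilde\theta_\epsilon=\Big(\prod_{v\text{ good}}\Pi_v\Big)\tilde\theta .$$
The operators $\Pi_v$ commute with $\mathbf d$ and with each other, and locally almost all equal $1$. So $\tilde\theta_\epsilon$ is closed and $\Gamma$-invariant.

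It vanishes where $\delta\le\epsilon$ and equals $\tilde\theta$ where $\delta\ge2\epsilon$. In between, only a bounded number of $v$ occur, by (a), so the Fourier estimate of Step 2 still holds. By (b), its value at $(x,\bar x)$ vanishes when $\Lambda'$ has a short vector, independently of $\epsilon$. Thus the lifts of $\alpha$ by $\tilde\theta_\epsilon(x,\bar x)$ converge locally uniformly to its lift by $\tilde\theta(x,\bar x)$ as $\epsilon\to0$.

It remains to prove the following: *in cohomology with supports proper over $Y_n(\mathfrak f)$, the class of $\tilde\theta_\epsilon(x,\bar x)$ is integral and independent of $\epsilon$.*

**Step 4. The model over $R$.** We may replace $R$ by a discrete valuation ring over which all the data are defined. The abelian scheme $A=E\otimes_{\mathcal O}L$ has complex points $Z/L$. The isogeny $A\to A_0=E\otimes_{\mathcal O}L_0$ is étale, since $\mathfrak{fl}$ is prime to $\mathfrak p$. Let $A^\flat$ be the pullback to $A$ of the universal vector extension of $A_0$. Its complex points are the pairs $(z,w)$ modulo $\{(b,\bar b):b\in L\}$.

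The point $(x,\bar x)$ maps to zero in the extension of $A_0$, so it is an $R$-point of $A^\flat$. Since $p$ is unramified, the action of $\mathcal O$ splits the Lie algebra of $A^\flat$ over $R$. By Legendre's relation, the entries of $\Omega z$ and $2\pi i\,\Omega^{-1}w$ are $R$-coordinates on it.

Take the functions on $A^\flat$ of degree at most $l$ along the fibres, with values in $\mathrm{Hom}(M',M)$. Twist them by the line bundle $\mathcal L_y$ that $y$ defines through the étale covering $E\otimes\mathfrak l'L\to A$. This is a model $\mathcal F_R$ of $\mathcal F$ with three properties.

(i) Evaluation at $(x,\bar x)$ is defined over $R$.

(ii) The local cohomology of $\mathcal F_R$ along the zero section is concentrated in degree $d$. It contains the $\Gamma$-invariant class
$$\mathrm{res}=(2\pi i)^l\,\Omega^{-d-k-l}\,S(-\partial_z,w)\delta_0 .$$
Indeed, $\Omega^{-d}\delta_0$, $\Omega^{-1}\partial_z$ and $2\pi i\,\Omega^{-1}w$ are all defined over $R$.

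(iii) If $v$ is good and $T$ is a closed subset stable under translation by $E_v$, then $H^*_T(A,\mathcal F_R)=0$. The same holds for $\mathcal F$ and closed subsets of $Z/L$.

To see (iii), note that $y$ has order prime to $p$, so $\mathcal L_y$ is nontrivial of degree zero on each fibre of $A\to A/E_v$. The sheaf $\mathcal F_R$ is an iterated extension of copies of $\mathcal L_y$. Its derived direct image on $A/E_v$ therefore vanishes.

**Step 5. Comparison.** Let $C_R$ be the complex of global sections of the Godement resolution of $\mathcal F_R$. On $Z/L$, the $\mathcal F$-valued Dolbeault currents that are smooth away from $0$ resolve $\mathcal F$, since convolution with the Bochner–Martinelli kernel does not enlarge singular supports. Let $C$ be the global sections of the total Godement resolution of this complex. Then $C$ contains these currents and receives a map from $C_R$. Both maps respect supports, the action of $\Gamma$, and evaluation at $(x,\bar x)$.

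Triangulate $X$ equivariantly by simplices of diameter at most $1$. For a simplex $\sigma$, let $A(\sigma)$ be the abelian subscheme generated by the $E_v$ for good $v$ with $|v|\le1$ somewhere on $\sigma$. Let
$$T(\sigma)=A(\sigma)(\mathbb C)+\{z:|z|\le1\text{ somewhere on }\sigma\}.$$
Both increase with $\sigma$. Let $X^0$ be the subcomplex on which $A(\sigma)=0$. Let $X^\epsilon$ be the subcomplex of simplices on which $\delta\le\epsilon$ everywhere. They are disjoint.

A *cocycle* will mean an equivariant simplicial cocycle $(c_\sigma)$ of total degree $d$, with values in $C_R$ or $C$. Thus $c_\sigma$ has degree $d-\dim\sigma$, and its differential is $\pm c_{\partial\sigma}$. Since $\Gamma$ acts freely, cocycles and homotopies can be built by induction on the dimension, one orbit at a time, whenever the obstruction groups vanish.

By (ii), there is a $C_R$-valued cocycle $c$ on $X^0$, supported on the zero section, whose value at each vertex represents $\mathrm{res}$. Extend it by zero on $X^{1/2}$. By (iii), it extends to $X$ with $c_\sigma$ supported on $A(\sigma)$.

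By Stokes' theorem, $c^\epsilon_\sigma=\int_\sigma\tilde\theta_\epsilon$ is a $C$-valued cocycle. It is supported on $T(\sigma)$ and vanishes on $X^\epsilon$. On $X^0$, both $c$ and $c^\epsilon$ are homotopic to the constant cocycle $\mathrm{res}$, with supports in $T(\sigma)$. For $c^\epsilon$ this is (3.1). For $c$ it holds because $H^i_{\{0\}}(Z/L,\mathcal F)=0$ for $i<d$. By (iii), the resulting homotopy between $c$ and $c^\epsilon$ extends to $X$, with supports in $T(\sigma)$ and equal to zero on $X^\epsilon$.

Now evaluate at $(x,\bar x)$. Suppose that $\Lambda'$ has a very short vector at some point of $\sigma$. Then $x\notin T(\sigma)$ by (b). Also, the homomorphism $A\to E\otimes\mathfrak l\Lambda$ given by evaluation at $e$ kills $A(\sigma)$ and sends $x$ to a nonzero $\mathfrak l$-torsion point. So the section $x$ misses $A(\sigma)$, even in the special fibre.

By Step 2, the evaluations of $c$, of $c^\epsilon$ and of the homotopy therefore all have support proper over $Y_n(\mathfrak f)$. The evaluation of $c$ takes values in a resolution of $\mathrm{Hom}(M',M)$ over $R$, and it does not involve $\epsilon$. This proves the claim at the end of Step 3. ∎

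### 3.4. Relation to the Eisenstein series

The lattice $I_R(\chi,\mathfrak f)$ is spanned by the sections $f$ supported on a single set $\mathcal K_n(\mathfrak f)\,g_0\,B(\mathbb A_f)$, with $g_0\in\mathrm{GL}_n(\widehat{\mathcal O})$ and $f(g_0)=1$. Fix one of them. Let $f'\in I_R(\chi',\mathfrak f)$ be the analogous section for the identity of $\mathrm{GL}_m$. Let $x_0:K^m\to K^n$ be the inclusion, and take the first factor of $\Phi$ to be the characteristic function of $g_0x_0\bmod\mathfrak f$.

**Proposition 3.2.** *For $s_n=0$ we have*
$$\Theta\big(\mathrm{Eis}(f',s)\big)=c(s)\prod_{i<n}L^{\rm alg}_{\mathfrak f}(\chi_{in},s_i)\cdot\mathrm{Eis}(f,s),$$
*where $c$ is entire and $c(0)\sim\prod_{i<n}(1-\chi_{in}(\mathfrak l))(1-\chi_{ni}(\mathfrak l'))$.*

*Proof.* Both sides are meromorphic by Proposition 3.1. We may therefore take $\operatorname{Re}(s_i-s_{i+1})\gg0$, where the following computation converges absolutely. Only injective $x$ contribute to $\theta$, and $\gamma\mapsto\gamma x_0$ identifies $\mathrm{GL}_n(K)/B(K)$ with the injective matrices modulo the Borel subgroup of $\mathrm{GL}_m(K)$. Unfolding gives
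$$\Theta(\mathrm{Eis}(f',s))=\sum_{\gamma}F(g^{-1}\gamma)\int_{X_m}\varphi(\gamma x_0,\overline{\gamma x_0})\wedge r(1,h')^{-s}\omega'_1,$$
$$F(g)=\int_{\mathrm{GL}_m(\mathbb A_f)}\Phi(gx_0g')f'_s(g'^{-1})\,dg',$$
where $\mathcal K_m(\mathfrak f)$ has volume $1$. The function $F$ transforms like $f_s$.

*The finite places.* At $v\mid\mathfrak{fl}$ and $g\in\mathrm{GL}_n(\mathcal O_v)$, only $g'\in \mathrm{GL}_m(\mathcal O_v)$ contributes, and $F_v=f_{s,v}$. For $v\nmid\mathfrak f$ of norm $q$, put $\alpha_i=\chi_{in}(v)q^{-s_i}$. If $v\ne\mathfrak l,\mathfrak l'$, then (2.1) gives $F_v=\prod(1-\alpha_i)^{-1}f_{s,v}$.

At $\mathfrak l'$, Möbius inversion on the image of $y_0$ gives
$$\Phi_{v}(x)=\sum_{j=0}^m(-1)^{m-j}q^{\binom{m-j}2+nj}\,\#\big\{\Lambda_1\supset\mathcal O_v^m:\ \Lambda_1/\mathcal O_v^m\simeq\mathbb F_q^{\,j},\ x\Lambda_1\subset\mathcal O_v^n\big\}.$$
The $j$-th count multiplies the unramified integral by the eigenvalue $T_j$ of the $j$-th Hecke operator. Tamagawa's identity reads $\sum_j(-1)^jq^{\binom j2}T_jX^j=\prod(1-\alpha_iX)$. Since $\binom{m-j}2+nj=\binom m2+\binom j2+2j$, we obtain
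$$F_{v}=\pm q^{\binom m2}\prod_i\frac{1-q^2\alpha_i}{1-\alpha_i}\;f_{s,v}.$$
At $s=0$ we have $q^2\alpha_i=\chi_{ni}(\mathfrak l')^{-1}$.

*The infinite place.* By equivariance we may take $\gamma=1$. Let $u=u(1,h)$, let $u_m$ be its upper left $m\times m$ block, and let $u'=u(1,h')$. The Gauss decompositions of $h$ and $h'$ give
$$\xi=u'\,\ell\cdot(\text{the first $m$ rows of }u^{-1}),$$
where $\ell$ is lower triangular with diagonal entries $\ell_i=r_i(1,h)/r_i(1,h')$. It follows that
$$S(\xi,x_0)\,u'v_0'=\prod\ell_i^{\lambda_i^\circ}\;uv_0,\qquad d\xi\wedge du'=\pm\prod\ell_i^{\,n-i}\;d\ell\wedge du'\wedge du .$$

Put $P=u_m^{-1}u'\ell$, so that $t=\operatorname{tr}P$ and $dP\wedge du=\pm\prod\ell_i^{\,i-1}d\ell\wedge du'\wedge du$. The integrand becomes
$$\pm\rho(\operatorname{tr}P)\prod_{i\le m}\ell_i^{\,a_i+s_i}\,\frac{dP}{\det P^m}\wedge r(1,h)^{-s}\omega_1 .$$
As $h'$ varies, $P$ runs over a fixed diagonal conjugate of the cone of positive hermitian matrices. This conjugation does not change $\ell_i$, $dP$ or the trace.

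If $\rho$ were $e^{-t}$, then (2.1) would give $\pm(2\pi i)^{N_m}\prod\Gamma(a_{in}+s_i)$ for the integral over $P$. By homogeneity, our $\rho$ multiplies this by
$$\Gamma\big(d+k+\textstyle\sum s_i\big)^{-1}\displaystyle\int\rho(t)\,t^{d+k+\sum s_i-1}dt,$$
which is entire and equals $1$ at $s=0$. Finally, $\sum_i b_{in}=l+N_m$ and $\sum_i(a_{in}+b_{in})=d+k+l$. So the powers of $2\pi i$ and $\Omega$ are exactly those in $\prod_i L^{\rm alg}_{\mathfrak f}(\chi_{in},s_i)$. ∎

## 4. Denominators of the Eisenstein cohomology

### 4.1. The upper bound

**Theorem 4.1.** *Let $\mathfrak f$ be prime to $\mathfrak p$ and let $\chi$ be generic. For $f\in I_R(\chi,\mathfrak f)$, the form*
$$\prod_{i<j}L_{\mathfrak f}^{\rm alg}(\chi_{ij},s_i-s_j)\cdot\mathrm{Eis}(f,s)$$
*is holomorphic at $s=0$, and its value there is closed and integral. In particular, if $\mathbf L_{\mathfrak f}(\chi)\ne0$, then $\mathrm{Eis}(f)$ is defined and $\mathbf L_{\mathfrak f}(\chi)\in\mathrm{Den}(\mathcal L_{\rm Eis})$.*

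*Proof.* We use induction on $n$. For $n=1$ the series at $s=0$ is the function $g\mapsto\chi_1(g)f(1)$, which is $R$-valued on our representatives.

Twisting all the $\chi_i$ by a character $\nu$ multiplies the series on the component $g$ by the unit $\nu(\det g)$. Adding a constant to all the $s_i$ multiplies it by a nowhere vanishing holomorphic factor. So we may assume $\chi_n=1$ and $s_n=0$.

The tuple $\chi'$ is generic, so the theorem holds for it. Choose distinct $\mathfrak l,\mathfrak l'$ as in the definition of genericity, so that $c(0)$ is a unit. Now apply $\Theta$ to the normalized series for $f'$ and use Propositions 3.1 and 3.2. ∎

### 4.2. A Rankin–Selberg period

From now on $p=\mathfrak{pq}$ is split, $\mathfrak f$ is prime to $p$, $\chi$ is generic and $\mathbf L_{\mathfrak f}(\chi)\ne0$.

**Auxiliary characters.** Choose a split prime $\mathfrak r\nmid6p\mathfrak f$. The units of $\mathcal O$ inject into $(\mathcal O/\mathfrak r)^\times$, so there is a Hecke character $\nu_0$ of type $(-1,0)$ and conductor exactly $\mathfrak r^2$. Let $\nu_1$ be as in Proposition 2.1, of conductor dividing $\mathfrak q^r$ with $r\ge1$. Put
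$$\nu=\nu_0\nu_1,\qquad\mathfrak n=\mathfrak f\mathfrak q^r\mathfrak r^2,\qquad\eta_j=\chi_{n-j}^{-1}\,\nu\quad(1\le j\le m).$$
Then $\eta_{ij}=\chi_{n-j,n-i}$, so $\eta$ is generic. A critical character never takes the value $1$ at a split prime. Hence $\mathbf L_{\mathfrak n}(\chi)$ and $\mathbf L_{\mathfrak n}(\eta)$ are nonzero.

The module $M'$ attached to $\eta$ has weights $(-\lambda_{n-j})_j$ and $(-\mu_{n-j})_j$. Up to a determinant twist, functoriality gives a $\mathrm{GL}_m$-map from $M$ to the module with weights $(\lambda_i)_{i\le m}$ and $(\mu_i)_{i\le m}$, sending $v_0$ to $v_0$. The Weyl module $M'$ maps into the dual of the latter. We obtain an invariant pairing
$$\beta:M\otimes M'\to R,\qquad \beta(v_0,\gamma_0'v_0')=\pm1 .$$

**Test vectors.** Let $\tau$ be the nilpotent matrix that sends each column of $\gamma_0$ to minus the sum of the previous columns. Over any field, its invariant subspaces are the members of the flag of $\gamma_0$. A proper nonzero member neither contains $e_n$ nor lies in $\langle e_1,\dots,e_m\rangle$. The upper left $m\times m$ block of $\tau$ is $e_k\mapsto e_k+\dots+e_m$, which is unipotent and preserves the flag of $\gamma_0'$. On $J=1+\mathfrak r\,\mathrm{Mat}_n(\mathcal O_{\mathfrak r})$, define the character
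$$\psi(k)=\nu_{\mathfrak r}\big(1+\operatorname{tr}\tau(k-1)\big).$$
This choice is modelled on the stable microlocalized vectors of Nelson–Venkatesh [NV].

Let $f\in I_R(\chi,\mathfrak n)$ and $f'\in I_R(\eta,\mathfrak n)$ be supported on $\mathcal K_n(\mathfrak n\mathfrak r^{-1})\gamma_0B(\mathbb A_f)$ and $\mathcal K_m(\mathfrak n\mathfrak r^{-1})\gamma'_0B(\mathbb A_f)$ respectively, with
$$f(k\gamma_0)=\psi(k_{\mathfrak r}),\qquad f'(k\gamma_0')=\psi(k_{\mathfrak r})^{-1}.$$
These are well defined. Indeed, $\psi$ is trivial on the stabilizer of the first flag, and it equals $\nu_{\mathfrak r}\circ\det$ on the stabilizer of the second flag in $J\cap\mathrm{GL}_m$.

Let $\iota:Y_m(\mathfrak n)\to Y_n(\mathfrak n)$ be the map $(h,g)\mapsto(h\oplus1,g\oplus1)$. We take $\sum s_i=0$, so that $\mathrm{Eis}(f,s)$ descends to the quotient by the scalars $\mathbb R_{>0}$.

**Lemma 4.2.** *The form $\iota^*\mathrm{Eis}(f,s)$ is rapidly decreasing, locally uniformly in $s$ once poles are cleared. If $c\,\mathrm{Eis}(f)$ is integral, then*
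$$c\int_{Y_m(\mathfrak n)}\beta\big(\iota^*\mathrm{Eis}(f)\wedge\alpha\big)\in R$$
*for every closed integral $M'_{\mathbb C}$-valued $N_m$-form $\alpha$ of moderate growth.*

*Proof.* View $\omega=\mathrm{Eis}(f,s)$ as a form on $Y=Y_n(\mathfrak n\mathfrak r^{-1})/\mathbb R_{>0}$ with coefficients twisted by $\psi$. This does not affect integrality, as the covering has degree prime to $p$. Call a proper nonzero subspace of $K^n$ *active*, on a given component, if $\psi$ is nontrivial on the arithmetic subgroup of the unipotent radical of its stabilizer. Let $\partial$ be the union of the Borel–Serre faces whose flags consist of active subspaces. Then $Y^+=Y\cup\partial$ is open in the Borel–Serre compactification. We make three observations.

First, *the image of $\iota$ is relatively compact in $Y^+$.* Suppose that a sequence of hermitian lattices $\Lambda'\oplus\mathcal O$ tends to a boundary face. Each subspace in the corresponding flag is cut out by a large gap in the successive minima. So it is stable under the isometry $1\oplus(-1)$, and it either lies in $K^m$ or contains $e_n$. Its reduction modulo $\mathfrak r$ has the same property and is therefore not $\tau$-stable. Hence $\operatorname{tr}(\tau\,\cdot)$ is nonzero on the nilradical of the stabilizer of this reduction. By strong approximation the subspace is active. Note also that $\iota$ is proper as a map to $Y$, by Mahler's criterion.

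Second, *$\omega$ extends smoothly to $Y^+$ and vanishes to infinite order along $\partial$.* Its constant term along the stabilizer of an active subspace is zero. By [MW, I.2.10], it therefore decreases faster than any power of the corresponding simple root, together with all derivatives. With the first observation, this proves the rapid decay of $\iota^*\omega$.

Third, *the twisted local system has no cohomology on $\partial$, even over $R$.* The map from $\partial$ onto its image in the reductive Borel–Serre compactification is proper, and its fibres are nilmanifolds. On each fibre $M$ is unipotent and $\psi$ is nontrivial of order prime to $p$. So the cohomology of each fibre vanishes.

Thus $H^*(Y^+,\partial)\simeq H^*(Y)$, over $R$ and over $\mathbb C$. Take $s=0$. Forms vanishing near $\partial$ and forms vanishing to infinite order along $\partial$ both compute the relative cohomology. Hence $c\omega=\omega_0+d\omega_1$, where $\omega_0$ vanishes near $\partial$ and has integral relative class, and $\omega_1$ vanishes to infinite order along $\partial$. Then $\iota^*\omega_0$ is an integral class with compact support, and $\iota^*\omega_1$ is rapidly decreasing. Stokes' theorem and the integrality of the cup product finish the proof. ∎

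**Proposition 4.3.** *We have*
$$\mathbf L_{\mathfrak n}(\chi)\,\mathbf L_{\mathfrak n}(\eta)\int_{Y_m(\mathfrak n)}\beta\big(\iota^*\mathrm{Eis}(f)\wedge\mathrm{Eis}(f')\big)\sim L^{\rm alg}_{\mathfrak n}(\nu,0)^m\prod_{i<j\le m}L^{\rm alg}_{\mathfrak n}(\chi_{ij}\mathcal N\nu,0)\prod_{i<j\le n}L^{\rm alg}_{\mathfrak n}(\chi_{ij}\nu^{-1},0).$$

*Proof.* Replace the two series by $\mathrm{Eis}(f,s)$ and $\mathrm{Eis}(f',s')$. The integral is meromorphic in $(s,s')$ by Lemma 4.2. We compute it when the real parts in Lemma 2.3 decrease with large gaps; the computation shows that everything converges absolutely there.

By the support condition at $\mathfrak r$, only pairs of flags in the open orbit (2.3) contribute. The group $\mathrm{GL}_m(K)$ permutes these simply transitively. The integral unfolds to
$$\sum_{g\in\mathrm{GL}_m(\mathbb A_f)/\mathcal K_m(\mathfrak n)}f_s(g^{-1}\gamma_0)f'_{s'}(g^{-1}\gamma'_0)\ \times\int_{X_m}r^{-s}r'^{-s'}\beta(\iota^*\omega_{\gamma_0}\wedge\omega'_{\gamma_0'}),$$
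where $r=r(\gamma_0,h\oplus1)$ and $r'=r(\gamma_0',h)$.

Since (2.3) is an open immersion over $\mathbb Z$, at $v\mid\mathfrak n$ only $g\equiv1\bmod\mathfrak n\mathfrak r^{-1}$ contributes. The local factor is $1$ at $v\mid\mathfrak{fq}$, and it is the unit $\mathcal N(\mathfrak r)^{m^2}$ at $\mathfrak r$. At $v\nmid\mathfrak n$ it is the integral of Lemma 2.3.

The archimedean factor is also such an integral. Let $u=u(\gamma_0,h\oplus1)$ and $u'=u(\gamma_0',h)$. As $\gamma_0$ is real, we have $\gamma_0u=(h\oplus1)^{-1}(\gamma_0^t)^{-1}\ell$, where $\ell$ is lower triangular with diagonal $r$. Hence, modulo lower triangular matrices,
$$u^{-1}du\equiv-\ell^{-1}\,\gamma_0^t\,(dh\,h^{-1}\oplus0)\,(\gamma_0^t)^{-1}\,\ell,$$
and similarly for $u'$. The differential of (2.3) is invertible over $\mathbb Z$. Taking the top exterior power therefore gives
$$du\wedge du'=\pm\prod_ir_i^{\,2i-n-1}\prod_jr_j'^{\,2j-m-1}\;\frac{\bigwedge dh_{ij}}{\det h^m}.$$

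For the coefficients, we have $\ell v^-=r^{-\lambda}v^-$, and likewise for $M'$. The factors $h^{-1}$ cancel by invariance of the pairing. The matrices $(\gamma_0^t)^{-1}$ and $\gamma_0$ do not change the images of $v^-$ and $v^+$ under the map defining $\beta$. So the coefficients pair to $\pm r^{-\lambda}r'^{-\lambda'}$, where $\lambda'_j=-\lambda_{n-j}$. The archimedean factor is thus $\pm(2\pi i)^{N_m}I_n(a+s,a'+s')$, where $\eta_j$ has type $(-a'_j,\ast)$.

By Lemma 2.3, up to a unit the period is $(2\pi i)^{N_m}$ times a quotient of $L$-functions, each with its gamma factor. The denominator involves the $\chi_{ij}$ and $\eta_{ij}$ with $i<j$. The numerator involves $\chi_i\eta_j\mathcal N^{n-i-j}$ for $i+j\le n$, and $(\chi_i\eta_j)^{-1}\mathcal N^{i+j-n-1}$ for $i+j>n$. These are the characters in the statement.

Their types are $(-1,0)$, $(-a_{ij},b_{ij}+1)$ and $(1-a_{ij},b_{ij})$, all critical. The sum of the $b$'s in the numerator exceeds that in the denominator by $N_m$. The sums of the $a+b$ agree, since $m+N_m=N_n$. So the periods match, and we may put $s=s'=0$. ∎

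### 4.3. The lower bound

The test vector $f$ has level $\mathfrak n$. We need to reach it from level $\mathfrak f$ without losing powers of $p$.

**Lemma 4.4.** *If $c\,\mathbf L_{\mathfrak f}(\chi)\,\mathcal L_{\rm Eis}\subset\mathcal L_0$, then $c\,\mathbf L_{\mathfrak n}(\chi)\,\mathrm{Eis}(f)$ is integral on $Y_n(\mathfrak n)$.*

*Proof.* Right translation by $a$ on the spaces $Y_n$ corresponds to $(af)(x)=f(a^{-1}x)$ on sections. Pullbacks, transfers and translations by elements with $p$-component in $\mathrm{GL}_n(\mathcal O\otimes\mathbb Z_p)$ preserve integrality.

Let $f_v^\circ$ be the normalized spherical vector, and put $e_v=\prod_{i<j}(1-\chi_{ij}(v))$. Replacing $f_{\mathfrak q}$ and $f_{\mathfrak r}$ by spherical vectors gives an element of $I_R(\chi,\mathfrak f)$, and $\mathbf L_{\mathfrak n}(\chi)=e_{\mathfrak q}e_{\mathfrak r}\mathbf L_{\mathfrak f}(\chi)$. So it suffices, for $v=\mathfrak q$ and $v=\mathfrak r$, to send $f_v^\circ$ to a unit multiple of $e_vf_v$ by an operator that preserves integrality. Let $\varpi$ be a uniformizer at $v$ and $t=\operatorname{diag}(1,\varpi,\dots,\varpi^{n-1})$.

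*The prime $\mathfrak q$.* Elements of $\mathrm{GL}_n(K_{\mathfrak q})$ act on the integral structure through the factor $\Delta_\mu$. There the eigenvalues of $t$ are divisible by $t^\mu\sim\chi(t)$. Hence $\chi(t)^{-1}t$ preserves integrality, and so does the Hecke operator
$$\mathcal U=\chi(t)^{-1}\sum_{u\in U^-(\mathcal O_{\mathfrak q})/tU^-(\mathcal O_{\mathfrak q})t^{-1}}ut$$
at lower triangular Iwahori level.

Put $\alpha_i=\chi_i(\mathfrak q)p^{-i}$. By [Ca], the eigenvalues of $\mathcal U$ on the Iwahori-fixed vectors are $\prod_i(\alpha_{w(i)}/\alpha_i)^{i-1}$ for $w\in S_n$. The valuations $\mu_i-i$ of the $\alpha_i$ decrease strictly. So only $w=1$ gives a unit, and the projector onto its eigenline is a polynomial in $\mathcal U$ over $R$.

This line is spanned by the section $f_1$ supported on $U^-(\mathcal O_{\mathfrak q})B$ and equal to $1$ on $U^-(\mathcal O_{\mathfrak q})$. The analytically continued integral over $U^-$ is $\mathcal U$-invariant and takes the value $1$ on $f_1$. By the Gindikin–Karpelevich formula, the projection of $f^\circ_{\mathfrak q}$ is therefore
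$$\prod_{i<j}\frac{1-\chi_{ij}(\mathfrak q)}{1-p\chi_{ij}(\mathfrak q)}\;f_1\sim e_{\mathfrak q}f_1 .$$

Now apply $\chi(t)^{-r}t^r$ and transfer to full level $\mathfrak q^r$. This transfer is the sum over $U^-(\mathfrak q^r)/t^rU^-(\mathcal O_{\mathfrak q})t^{-r}$. It turns $f_1$ into the section supported on $U^-(\mathfrak q^r)B$ and equal to $1$ on $U^-(\mathfrak q^r)$. Translation by $\gamma_0$ gives $f_{\mathfrak q}$.

*The prime $\mathfrak r$.* After conjugation by $\mathrm{GL}_n(\mathbb Z)$, we may assume that $\tau$ is the upper triangular Jordan block and that $f_{\mathfrak r}$ is supported on $JB$. A section with the same $J$-equivariance as $f_{\mathfrak r}$ can be nonzero only at flags whose reduction is $\tau$-stable. So it is a multiple of $f_{\mathfrak r}$. The projector $e_\psi$ onto this line preserves integrality, since $J$ has pro-order prime to $p$.

The restriction of $\psi$ to $J\cap U^-$ extends to a generic character of $U^-$, of conductor $\mathfrak r^2$ on each simple root group. Let $W$ be the corresponding Jacquet integral. Then $W(f_{\mathfrak r})=\operatorname{vol}(J\cap U^-)\sim1$, and $W(t^2f_{\mathfrak r}^\circ)\sim e_{\mathfrak r}$ by the Casselman–Shalika formula [CS].

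The vector $t^2f^\circ_{\mathfrak r}$ is fixed by $J\cap B$, on which $\psi$ is trivial. So $e_\psi$ acts on it as a twisted average over $J\cap U^-$, which does not change $W$. Hence $e_\psi t^2f_{\mathfrak r}^\circ\sim e_{\mathfrak r}f_{\mathfrak r}$. ∎

**Theorem 4.5.** *Let $p>n+1$ be split and prime to $\mathfrak f$. If $\chi$ is generic and $\mathbf L_{\mathfrak f}(\chi)\ne0$, then $\mathrm{Den}(\mathcal L_{\rm Eis})=\mathbf L_{\mathfrak f}(\chi)R$.*

*Proof.* One inclusion is Theorem 4.1. Conversely, let $c\,\mathbf L_{\mathfrak f}(\chi)\in\mathrm{Den}(\mathcal L_{\rm Eis})$. The form $c\,\mathbf L_{\mathfrak n}(\chi)\mathrm{Eis}(f)$ is integral by Lemma 4.4. The form $\mathbf L_{\mathfrak n}(\eta)\mathrm{Eis}(f')$ is integral by Theorem 4.1, since $\mathfrak n$ is prime to $\mathfrak p$. By Lemma 4.2, $c$ times the right-hand side of Proposition 4.3 lies in $R$, for every $\nu_1$.

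Each of the $m^2$ characters there is a fixed critical character twisted by $\nu_1^{\pm1}$. Its reduction is ramified at $\mathfrak r$, because $\nu_0$ is nontrivial on $1+\mathfrak r\mathcal O_{\mathfrak r}$. Letting the order of $\nu_1$ tend to infinity, Proposition 2.1 gives $\operatorname{ord}_p(c)\ge0$. ∎

### 4.4. Level one

**Corollary 4.6.** *Let $\chi_\circ$ be unramified of type $(-2,0)$, and take $\mathfrak f=\mathcal O$ and $\chi_i=\chi_\circ^{\,n-i}$. At every split prime $p>n+1$,*
$$\mathrm{Den}(\mathcal L_{\rm Eis})=\prod_{k=1}^{n-1}L^{\rm alg}(\chi_\circ^k\mathcal N^{k-1},0)^{n-k}\,R .$$
*For class number one and $n=3$, this ideal is generated by $G_2^2(g_2-12G_2^2)$, evaluated at the lattice $\Omega\mathcal O$.*

*Proof.* Here $\lambda=(n-1,\dots,n-1)$ and $\mu=0$. So (1.1) holds and $\mathbf L_{\mathcal O}(\chi)\neq0$. We have $\chi_{ij}=\chi_\circ^k\mathcal N^{k-1}$ with $k=j-i$, and Theorem 4.5 gives the first formula.

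For class number one, $2L^{\rm alg}(\chi_\circ,0)=G_2$. The value $2L(\chi_\circ^2\mathcal N,0)$ is the regularized sum $\sum'\bar\alpha/\alpha^3$, which is a Maass–Shimura derivative of $G_2$. Ramanujan's formula for the derivative of $E_2$ then gives $L^{\rm alg}(\chi_\circ^2\mathcal N,0)\sim G_2^2-5G_4$. We conclude with $g_2=60G_4$. ∎
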